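\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Mb}{\overline M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{On Stable Limits of Hypersurfaces and Points on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the KSBA limit of a family of quintic surfaces is determined, up to finitely many possibilities, by the limit in $\Mb_{0,80}$ of the critical values of a Lefschetz pencil. An analogous statement holds for all varieties of general type. We deduce that the KSBA compactification of the canonical models of bounded volume has at most singly exponentially many boundary divisors. For hypersurfaces of degree $d$ and dimension $n\ge2$, their number is $\exp(d^{\,n+1+o(1)})$.
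\end{abstract}
\maketitle

\section{Introduction}

The moduli space of quintic surfaces, studied by Horikawa \cite{Ho}, has two natural compactifications. Gallardo \cite{Ga} described the GIT quotient as a step towards the other one, the space of stable surfaces of Koll\'ar, Shepherd-Barron and Alexeev \cite{KSB,Al94}. Individual boundary divisors of the latter are known \cite{Ra}. However, a stable limit is the output of a minimal model program, and the GIT limit does not determine it. This raises two questions. Which explicit data of a degenerating equation control its stable limit? And how large is the boundary? We give an answer to the first question in every degree and dimension, and use it to estimate the second.

\subsection{Brief Description of the Results}

Let $\Mb_{n,d}$ be the closure, in the moduli space of stable varieties, of the locus of smooth hypersurfaces of degree $d\geq n+3$ in $\PP^{n+1}$. A Lefschetz pencil of plane sections of a smooth surface of degree $d$ has $b=d(d-1)^2$ singular members. They give a point of $M_{0,b}/S_b$. For quintics, $b=80$.

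\begin{thm}\label{A}
Let $d\ge5$, and let $\Gamma_d\subset(\Mb_{0,b}/S_b)\times\Mb_{2,d}$ be the closure of the set of pairs
\[
(\text{critical values of a Lefschetz pencil on }X,\ [X]).
\]
Then the projection $\Gamma_d\to\Mb_{0,b}/S_b$ is finite. Consequently, the normalized closure of the graph of
\[
|\cO_{\PP^3}(d)|\times\operatorname{Gr}(2,4)\dashrightarrow\Mb_{0,b}/S_b
\]
maps onto $\Mb_{2,d}$ by a morphism.
\end{thm}

Thus the indeterminacy of the map from equations to stable surfaces is resolved by the stable reduction of the roots of one binary form. Theorem \ref{main} is the general version. It applies to every variety of general type, with an iterated discriminant as the binary form.

Let $M$ be an irreducible closed subvariety of the moduli space of stable varieties whose general point is a canonical model. A \emph{boundary divisor} of $M$ is a prime divisor whose general point is not a canonical model. We write $\beta(M)$ for the number of boundary divisors.

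\begin{thm}\label{B}
For every $n\ge2$ there are constants $c,C>0$ such that, for all large $d$,
\[
\exp(c\,d^{\,n+1})\le\beta(\Mb_{n,d})\le\exp(C\,d^{\,n+1}\log d).
\]
\end{thm}

The general singular hypersurface is nodal, so all these divisors are exceptional over the GIT quotient. Their number is at least exponential in the dimension of the moduli space. By comparison, $\Mb_g$ has $\lfloor g/2\rfloor+1$ boundary divisors. A similar upper bound holds in general.

\begin{thm}\label{C}
For every $n\ge2$ there is a constant $C$ with the following property. Let $v\ge2$, and let $M$ run over the closures of the irreducible components of the moduli spaces of $n$-dimensional canonical models of volume at most $v$. Then
\[
\sum_M\bigl(1+\beta(M)\bigr)\le\exp(C\,v^{n+1}\log v).
\]
\end{thm}

The proof uses no explicit bound on the Cartier index of the limits. We do not obtain a list of the boundary divisors for $d=5$, and we do not know whether the factor $\log d$ in Theorem \ref{B} is needed.

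\subsection{Organization}
Section \ref{towers} proves a rigidity statement for degenerations of towers of curves. Section \ref{stable} transfers it to stable varieties and proves Theorem \ref{A}. The upper bounds are proved in Section \ref{upper}, and the lower bound in Section \ref{lower}.

\subsection{Related Work}
Boundedness of stable varieties is due to Alexeev \cite{Al94} and Hacon, McKernan and Xu \cite{HMX}. Catanese \cite{Ca} bounded the number of components of the moduli space of surfaces. We know of no earlier bound of this kind for the KSBA boundary.

Degenerating a variety through fibrations in curves is the method of de Jong \cite{dJ}. The models in Lemma \ref{models} come from the work of Mochizuki \cite{Mo} and Saito \cite{Sa}. Abramovich and Vistoli \cite{AV} compactified the moduli of fibered surfaces, and Patakfalvi \cite{Pa} studied the rigidity of towers. Our main point is that rigidity persists on the special fiber, although some components there become isotrivial. Lemma \ref{cluster}, which deals with these components, is a counterpart of the irreducibility of monodromy proved by Shiga \cite{Sh} and McMullen \cite{Mc}. Lemma \ref{sub} plays the role of the reduction morphisms of \cite{ABIP,MZ}. The lower bound combines toric degenerations, as used in \cite{Al02}, with Friedman's deformation theory \cite{Fr}.

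\subsection{Notation}
All fields contain $\CC$, and $n\geq 2$. A canonical model is a projective variety with canonical singularities and ample canonical class. We denote by $\Mb$ the coarse moduli space of stable $n$-folds. For fixed volume it is projective. Stable pairs with reduced boundary and fixed volume form a proper Deligne--Mumford stack. For these facts see \cite{Ko23}. By \emph{toroidal} we mean log regular in the \'etale topology. An object over an extension field of $\CC$ is \emph{constant} if it is obtained by base change from $\CC$.

\section{Stable Reduction of Towers of Curves}\label{towers}

\subsection{Towers and Their Models}

A \emph{family of hyperbolic curves} is the complement of a finite \'etale divisor of degree $r\geq0$ in a smooth proper family of connected curves of genus $g$, where $2g-2+r>0$.

\begin{defn}
A \emph{tower} over a field $L$ is a sequence $V_n\to\dots\to V_1$ such that:
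\begin{enumerate}
\item $V_1$ is the complement of $b\ge3$ ordered $L$-points of $\PP^1$;
\item each $V_k\to V_{k-1}$ is a family of hyperbolic curves that is not isotrivial over $\overline L$.
\end{enumerate}
The \emph{base} of the tower is the point $p\in M_{0,b}(L)$ defined by $V_1$. A \emph{presentation} of an $L$-variety $X$ is a tower together with a geometrically connected finite \'etale cover $W_X\to V_n$ that is birational to $X$.
\end{defn}

For each $(g,r)$, level structures give a normal projective variety $\overline N_{g,r}$ that is finite and surjective over the stack $\overline{\mathcal M}_{g,r}$ and \'etale over $\mathcal M_{g,r}$ (see \cite[2.24]{dJ}, \cite[Ch.~XVI]{ACG}). Let $N_{g,r}$ be the preimage of $\mathcal M_{g,r}$.

After a finite extension of $L$, we attach to a presentation a sequence of geometrically connected varieties
\begin{equation}\label{seq}
W=W_n'\to W_n\to W'_{n-1}\to\dots\to W_1'\to W_1=V_1.
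\end{equation}
For $k<n$, the map $W_k'\to W_k$ is a finite \'etale cover over which the family $V_{k+1}$ is classified by a morphism to some $N_{g,r}$, and $W_{k+1}=V_{k+1}\times_{V_k}W_k'$. The last map $W\to W_n$ is finite \'etale, chosen so that $W$ is Galois over $V_n$ and dominates $W_X$.

In the rest of this section, $\kappa$ is an algebraically closed field, $O=\kappa[[t]]$ and $K=\kappa((t))$. We freely replace $t$ by a root of $t$.

A \emph{model} of a smooth geometrically connected $K$-variety $U$ is a flat projective $O$-scheme $\cY\supset U$ such that $(\cY,\cY\setminus U)$ is toroidal, the special fiber $Y$ is reduced, and $K_{\cY}+\Delta$ is ample. Here $\Delta$ is the horizontal part of $\cY\setminus U$. A model is a stable family whose generic fiber is the log canonical model of $U$, so it is unique. The \emph{open components} of $Y$ are the connected components of the smooth locus of $Y\setminus\Delta$.

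We use three known results.
\begin{itemize}
\item[(P)] In characteristic zero, the normalization of a toroidal scheme in a finite \'etale cover of its interior is a Kummer log \'etale cover. In particular, it is toroidal \cite[Thm.~B]{Mo}.
\item[(E)] Suppose a morphism from the interior of such a scheme to $\mathcal M_{g,r}$ extends to $\overline{\mathcal M}_{g,r}$ at the generic points of the boundary. Then the induced map to the coarse space $\Mb_{g,r}$ extends everywhere \cite[Thm.~A]{Mo}.
\item[(R)] A smooth complex curve carries only finitely many non-isotrivial families of hyperbolic curves of a given type (Parshin, Arakelov; see \cite{IS} for the punctured case).
\end{itemize}
It follows from (R) that, for a smooth complex variety $B$, every morphism $B_\kappa\to (N_{g,r})_\kappa$ with positive-dimensional image is defined over $\CC$. Indeed, spread it out to $B\times T$, with $T$ a complex variety, and restrict to general curves in $B$. By (R), the map does not depend on the point of $T$.

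\begin{lemma}\label{models}
Let $\cY$ be a model of $U$.
\begin{enumerate}
\item Every geometrically connected finite \'etale cover of $U$ has a model, which is a Kummer cover of $\cY$.
\item Every morphism $U\to N_{g,r}$ extends to $\cY\to\overline N_{g,r}$. The resulting stable pointed curve $f:\cZ\to\cY$ is a model of the family of punctured curves over $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply (P), and adjoin a root of $t$ to make the special fiber reduced. The log canonical class is the pullback of that of $\cY$, so it is ample.

For (2), the extension exists by (E), because $\cY$ is normal and $\overline N_{g,r}$ is projective and finite over $\Mb_{g,r}$. At a node, $\cZ$ has an equation $xy=u$ with $u$ invertible on $U$. So $u$ is a monomial up to a unit, and $\cZ$ is toroidal. Its log canonical class is the sum of $f^*(K_\cY+\Delta)$ and the relative log dualizing class. The latter is nef and $f$-ample, so the sum is ample.
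\end{proof}

\begin{lemma}\label{descent}
Let $\cY$ be a model. If every open component of $Y$ has a constant finite \'etale cover, then the pair $(Y,\Delta|_Y)$ is constant.
\end{lemma}
\begin{proof}
Finite \'etale covers of constant varieties are constant. So each open component has a constant Galois cover. This cover is of log general type. Its automorphism group is therefore finite and defined over $\CC$, and the open component itself is constant.

The normalization of each component of $Y$, with its toroidal boundary, is the log canonical model of the open component. Hence it is constant. The gluing involution is an automorphism of the normalized conductor with its boundary. This is a disjoint union of constant stable pairs, so the involution is defined over $\CC$. These data glue to a unique stable pair \cite[5.3, 5.13]{Ko13}.
\end{proof}

\subsection{Rigidity on the Special Fiber}

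Let $f:\cZ\to\cY$ be as in Lemma \ref{models}(2), with special fiber $Z\to Y$. Let $\Sigma\subset Z$ be the scheme of nodes of the fibers. It is finite and unramified over $Y$.

The topological type of the fibers does not change along a toroidal stratum of $Y$. So each open component has a connected finite \'etale cover $Y_i'$ over which the family is glued from families of smooth pointed curves, each classified by a morphism to some $N_{g',r'}$. We call these families \emph{pieces}. Let $\overline Y_i'$ be the normalization in $Y_i'$ of the corresponding component of $Y$. The gluing nodes extend to disjoint sections over $\overline Y_i'$. Hence the pieces extend to stable pointed curves over $\overline Y_i'$, and the pullback of $Z$ is glued from them.

The irreducible components of $Z$ are the images of the pieces. We call a component \emph{isotrivial} if it is the image of an isotrivial piece. All fibers of such a piece over $\overline Y_i'$ are smooth and isomorphic.

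A \emph{vertical curve} is an irreducible component of a fiber $Z_y$. We regard it as punctured at the nodes and marked points. By construction:
\begin{itemize}
\item[$(*)$] For every point $y'\in\coprod_i\overline Y_i'$ above $y$, a vertical curve $P\subset Z_y$ lies in the fiber at $y'$ of exactly one piece. The components of $Z$ that contain $P$ are the images of these pieces.
\end{itemize}
Two components of $Z$ are \emph{linked} if they contain a common vertical curve. A \emph{cluster} is the union of the components in one class of the equivalence relation that this generates. By $(*)$ and the connectedness of $Y$, every cluster maps onto $Y$. A cluster is \emph{isotrivial} if all its components are.

\begin{lemma}\label{cluster}
Suppose that the family over $U$ is not isotrivial. Then no cluster is isotrivial, and no connected component of $\Sigma$ is \'etale over $Y$.
\end{lemma}
\begin{proof}
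\textbf{Claim A.} \emph{The nodes lying on an isotrivial cluster form a union of connected components of $\Sigma$ that is \'etale over $Y$.}

These nodes form a closed set. Let $q$ be one of them, lying on a vertical curve $P$ of the cluster. Along every branch of $Y$ at $f(q)$, the piece containing $P$ is isotrivial, so its fibers are smooth. Hence $q$ is a marked point of that piece. Therefore the node persists along every branch and stays on the cluster. Since $\Sigma\to Y$ is unramified and $Y$ is reduced, the claim follows.

\textbf{Claim B.} \emph{If a connected component $\Sigma'$ of $\Sigma$ is \'etale over $Y$, then every vertical curve through a node of $\Sigma'$ lies in an isotrivial cluster.}

Let $\tilde Y$ be a connected component of the double cover of $\Sigma'$ that orders the two branches of the node. As $O$ is complete, $\tilde Y\to Y$ lifts to a finite \'etale cover $\tilde\cY\to\cY$. Pull the family back to $\tilde\cY$. The tautological node over $\tilde Y$ is the special fiber of a connected component $A$ of the scheme of nodes. The map $A\to\tilde\cY$ is finite, and it is an isomorphism on special fibers, so it is a closed immersion.

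If $xy=u$ is a local equation of the family, then $A=(u=0)$. Thus $A$ is an effective Cartier divisor, and
\[
\cO(A)|_{\tilde Y}\cong(\psi'\otimes\psi'')^{-1},
\]
where $\psi',\psi''$ are the cotangent lines of the two branches. Let $H$ be ample on $\tilde\cY$ and let $e=\dim Y$. Intersection numbers agree on the generic and the special fiber, so
\begin{equation}\label{psi}
(\psi'+\psi'')\cdot H^{e-1}\cdot\tilde Y=-A_K\cdot H^{e-1}\le0.
\end{equation}

The $\psi$-classes are nef \cite[Ch.~XIV]{ACG}. They have positive degree on any generically smooth, non-isotrivial family over a complete curve. Indeed, the relative log dualizing class $\omega$ of such a family satisfies $\omega^2>0$, because $\kappa_1$ is ample. For a marked section $\sigma$ we have $\omega\cdot\sigma=0$, so $\sigma^2<0$ by the Hodge index theorem.

Hence \eqref{psi} forces both branches to lie on isotrivial pieces over every component of $\tilde Y$. Since $\tilde Y\to Y$ is \'etale, $(*)$ shows that the images of these pieces form a union of clusters. This proves Claim B.

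If the lemma fails, then by Claim B there is an isotrivial cluster. In every fiber $Z_y$, the vertical curves lying in isotrivial clusters then form a nonempty set. By Claims A and B this set is closed under adjacency, so it is all of $Z_y$. Thus all pieces are isotrivial, and the moduli map contracts $Y$ to a point. An ample class on $\Mb_{g,r}$ then has degree zero on the generic fiber of $\cY$ as well. This contradicts the hypothesis.
\end{proof}

\begin{prop}\label{rigid}
Consider a presentation over $K$, and let $p_0\in\Mb_{0,b}(\kappa)$ be the limit of its base. Then the variety $W$ in \eqref{seq} has a model $\cY$. Moreover:
\begin{enumerate}
\item if $p_0$ is a $\CC$-point, then $(Y,\Delta|_Y)$ is constant;
\item if $p_0\in M_{0,b}$, then $Y$ is normal.
\end{enumerate}
\end{prop}
\begin{proof}
The stable $b$-pointed curve over $O$ is a model of $W_1$, and it satisfies (1) and (2). Lemma \ref{models} gives models for all terms of \eqref{seq}. We check that each step preserves both properties.

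Under a Kummer cover, the new open components are finite \'etale over the old ones, so (1) is preserved by Lemma \ref{descent}. The special fiber of a model is normal exactly when it has one branch at each point. Kummer covers preserve the number of branches, so (2) is preserved.

Now consider a step $f:\cZ\to\cY$. Suppose $Y$ is normal. A node over the generic point of $Y$ would give a connected component of $\Sigma$ that is \'etale over $Y$. Lemma \ref{cluster} excludes this. So $Z$ is Cohen--Macaulay and smooth over $Y$ outside codimension two, and hence it is normal.

Suppose $(Y,\Delta|_Y)$ is constant. Then its strata and the covers $\overline Y_i'$ are defined over $\CC$. Call a piece, and its image in $Z$, \emph{bad} if its classifying morphism is not defined over $\CC$. By (R), a bad piece is isotrivial, and its fiber is a punctured curve that is not defined over $\CC$.

Let $Z_1$ be a bad component and let $Z_2$ be linked to it. The generic point of a common vertical curve lies in a toroidal stratum of $Z$ contained in $Z_1\cap Z_2$. That stratum maps onto a stratum of $Y$ with one-dimensional fibers. Hence $Z_1$ and $Z_2$ also share a vertical curve $P$ over a $\CC$-point of $Y$. Since $Z_1$ is bad, $P$ is not defined over $\CC$. If $Z_2$ were not bad, all its vertical curves over $\CC$-points would be defined over $\CC$. So $Z_2$ is bad.

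A bad piece would therefore produce an isotrivial cluster. By Lemma \ref{cluster}, there are no bad pieces. The punctured pieces are finite \'etale covers of the open components of $Z$, so Lemma \ref{descent} finishes the proof.
\end{proof}

\section{From Points on the Line to Stable Varieties}\label{stable}

\begin{lemma}\label{smooth}
Let $X$ be a $K$-variety with a presentation such that $p_0\in M_{0,b}$. After a finite extension of $K$, the variety $X$ is birational to the generic fiber of a smooth projective $O$-scheme.
\end{lemma}
\begin{proof}
The group $G=\operatorname{Gal}(W/W_X)$ acts on the model $\cY$ of $W$, by uniqueness. By Proposition \ref{rigid}, $Y$ is normal. So in each local toric chart, $t$ has order one along one ray and order zero along the others. The cone splits accordingly, and $\cY$ is locally the product of a toric variety with $\Spec O$.

Its functorial resolution $\cY'$ (see \cite{Te}) is therefore smooth over $O$, and $G$ acts on it. Linearizing the stabilizers shows that $\cY'/G$ is again formally locally a product with $\Spec O$. The functorial resolution of $\cY'/G$ is the required scheme.
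\end{proof}

By invariance of plurigenera \cite{Si}, if one fiber of a smooth projective $O$-scheme is of general type, then so is the other. Their canonical models then form a stable family.

\begin{lemma}\label{sub}
Let $f:(\cY,\Delta)\to S$ and $g:\cX\to S$ be stable families over a smooth variety. Suppose that the generic fiber $X$ of $g$ is a canonical model. Suppose also that the generic fiber of $f$ is normal and has a dominant, generically finite rational map to $X$. Then, for sufficiently divisible $m$, pullback of forms makes
\[
\cE_m=g_*\cO(mK_{\cX/S})\quad\text{a subbundle of}\quad\cF_m=f_*\cO(m(K_{\cY/S}+\Delta)).
\]
\end{lemma}
\begin{proof}
Both sheaves are locally free and commute with base change. Since $X$ is canonical, pullback gives an inclusion at the generic point of $S$.

Let $A\subset\CC(S)$ be the ring of a divisorial valuation. Let $\sigma$ be a top form on $S$ with a simple pole along this divisor. Call $\omega\in H^0(X,mK_X)$ \emph{logarithmic} if $\omega\wedge\sigma^{\otimes m}$ has a pole of order at most $m$ along every divisorial valuation lying over the closed point of $\Spec A$. By the ramification formula, this condition does not change under a finite extension of the function field of $X$.

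The scheme $\cX_A$, together with its special fiber, is log canonical. Hence every element of $\cE_m\otimes A$ is logarithmic. Conversely, a logarithmic form is regular in codimension one as a section of $mK_{\cX_A/A}$, so it lies in $\cE_m\otimes A$. The same argument shows that $\omega$ lies in $\cF_m\otimes A$ if and only if it is logarithmic. Therefore
\[
\cE_m\otimes A=(\cF_m\otimes A)\cap H^0(X,mK_X).
\]
Applied to the prime divisors of $S$, this extends the inclusion to a morphism $\cE_m\to\cF_m$. Every non-generic point of $S$ is the center of some $A$, and the cokernel over $A$ is torsion free. So the morphism is injective on every fiber.
\end{proof}

\begin{thm}\label{main}
Let $L$ be a finitely generated field over $\CC$. Let $X$ be a canonical model over $L$ with a presentation of base $p\in M_{0,b}(L)$. Let $\Gamma$ be the closure of the image of
\[
(p,[X]):\Spec L\to\Mb_{0,b}\times\Mb.
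\]
Then $\Gamma\to\Mb_{0,b}$ is finite, and the points of $\Gamma$ above $M_{0,b}$ correspond to canonical models.
\end{thm}
\begin{proof}
After a finite extension of $L$, form $W$ as in \eqref{seq}. It has a log canonical model, by Proposition \ref{rigid} applied over $\overline L((t))$. After a further finite extension, there is a smooth projective variety $S$ with function field $L$ and a surjective morphism $S\to\Gamma$ over which both this model and $X$ extend to stable families. Denote them by $(\cY,\Delta)\to S$ and $\cX\to S$. We may assume $\dim S>0$.

Given a non-generic point $s\in S$, choose a divisorial valuation centered at $s$. Completing its ring and extending the residue field gives a $\CC$-morphism $\Spec\kappa[[t]]\to S$. By uniqueness of stable limits, the pullback of $(\cY,\Delta)$ is the model of $W$ in Proposition \ref{rigid}. If $s$ lies above $M_{0,b}$, then $\cX_s$ is a canonical model by Lemma \ref{smooth}. This proves the second assertion.

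Suppose that a curve in $\Gamma$ is contracted to a point of $\Mb_{0,b}$. Choose a complete curve $B\subset S$ that maps onto it. Then $\cX$ is not isotrivial over $B$.

Apply Proposition \ref{rigid}(1) at the generic point of $B$; if $B=S$, use $\overline L[[t]]$. It shows that $(\cY,\Delta)$ is isotrivial over $B$. So this family becomes a product over a smooth finite cover $B'$ of $B$, and $\cF_m|_{B'}$ is trivial. By Lemma \ref{sub},
\[
\deg\cE_m|_{B'}\le0
\]
for all sufficiently divisible $m$. By Riemann--Roch, $(K_{\cX_{B'}/B'})^{n+1}\le0$. But this number is the degree of the CM line bundle, which is ample on $\Mb$ \cite{PX}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take the generic surface of degree $d$ with the generic pencil, and order the critical values. Blow up the base points and remove the singular fibers. This gives a family of curves $V_2\to V_1$. It is not isotrivial, since it has singular stable limits, so it is a presentation.

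The variety $\Gamma_d$ is the image of the corresponding $\Gamma$. By Theorem \ref{main}, it is finite over $\Mb_{0,b}/S_b$. Let $T$ be the normalized graph in the statement. The closure of the graph of $T\dashrightarrow\Mb_{2,d}$ is then finite and birational over $T$, so it is isomorphic to $T$.
\end{proof}

\section{Upper Bounds for the Boundary}\label{upper}

In this section, $c$ and $C$ denote constants that depend only on $n$. Let $\delta\ge2$, and let $\Af^\mu$ be the space of polynomials of degree at most $\delta$ in $z_1,\dots,z_{n+1}$. Thus $\mu=\binom{\delta+n+1}{n+1}$.

We use two forms of B\'ezout's inequality \cite{He}. Define the degree of an affine algebraic set as the sum of the degrees of all its irreducible components. Then the degree is submultiplicative under intersections. Moreover, a subset of $\Af^\mu$ defined by equations of degree at most $D$ has degree at most $D^\mu$.

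\subsection{Iterated Discriminants}

The following construction is the cylindrical decomposition of Collins \cite{Co}. Let $G(z_1,\dots,z_{k+1})$ have positive degree in $z_{k+1}$. Let $D(G)$ be the product of its leading coefficient with the first nonzero principal subresultant coefficient of $G$ and $\partial G/\partial z_{k+1}$. At every point where $D(G)\ne0$, the degree of $G$ in $z_{k+1}$ and its number of distinct roots take their generic values.

Given $F$ of positive degree in $z_{n+1}$, set $F_{n+1}=F$, $z_0=0$, and
\[
F_k=D(F_{k+1})\cdot z_k(z_k-1)(z_k-z_{k-1}),\qquad V_k=(F_1\cdots F_k\ne0)\subset\Af^k
\]
for $k=n,\dots,1$. For $k\geq2$, the map $V_k\to V_{k-1}$ is a family of punctured rational curves. It is not isotrivial, because $0,1,\infty,z_{k-1}$ are among the punctures. If $F$ is geometrically irreducible, then $(F=0)$ is finite \'etale over $V_n$. So we obtain a presentation of $(F=0)$ over the splitting field of $F_1$. Its base consists of $\infty$ and the distinct roots of $F_1$.

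The \emph{type} of $F$ records, for $1\le k\le n+1$, the degree of $F_k$ in $z_k$ and its generic number of distinct roots. For a fixed type, each $F_k$ is given by a fixed polynomial in the $z_i$ and the coefficients of $F$. Its total degree $D_k$ satisfies $D_{n+1}\le\delta+1$ and $D_k\le2D_{k+1}^2+3$. Hence $D_k\le\delta^c$.

After enlarging $c$, we have $b\le\delta^c$, and there are at most $\delta^c$ types. The polynomials of a given type form an open subset of an algebraic set defined by equations of degree at most $\delta^c$. These equations say that certain coefficients of the $F_k$ and of their subresultants vanish.

\subsection{Counting Divisors}

Let $T\subset\Af^\mu$ be an irreducible closed subvariety. Suppose that its generic point is a geometrically irreducible polynomial defining a variety of general type. Let $M_T\subset\Mb$ be the closure of the moduli point of its canonical model.

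\begin{prop}\label{count}
We have $\beta(M_T)\le\deg T\cdot\delta^{C\mu}$.
\end{prop}
\begin{proof}
Let $\Gamma$ be the variety of Theorem \ref{main} for the presentation above. Put $r=\dim\Gamma\le\mu$. Let $E$ be a boundary divisor of $M_T$. Near its generic point, $E$ is the zero set of one function. So some prime divisor $E'$ of the normalization of $\Gamma$ dominates $E$. By Theorem \ref{main}, the image of $E'$ in $\Mb_{0,b}$ has dimension $r-1$ and lies in the boundary.

The cross-ratios embed $\Mb_{0,b}$ in a product of projective lines, and some cross-ratio vanishes on each boundary divisor. So there are cross-ratios $\lambda_1,\dots,\lambda_{r-1}$ that are algebraically independent on $E'$, and a cross-ratio $\lambda_r$ that vanishes on $E'$. Then $\lambda=(\lambda_1,\dots,\lambda_r)$ is a transcendence basis of $\CC(\Gamma)$. On $\CC(\lambda)$, the valuation $\operatorname{ord}_{E'}$ is a multiple of the $\lambda_r$-adic valuation.

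The restriction of $\operatorname{ord}_{E'}$ to $L_\lambda=\CC(M_T)(\lambda)$ determines $E$. Therefore a given tuple $\lambda$ accounts for at most $[L_\lambda:\CC(\lambda)]$ boundary divisors.

The tuple involves $s\le4r$ roots $y_1,\dots,y_s$ of $F_1$. The field $\CC(T)(y_1,\dots,y_s)$ contains $L_\lambda$. It is the function field of an irreducible component $T'$ of
\[
\{(F,y)\in T\times\Af^s : F_1(y_1)=\dots=F_1(y_s)=0\},
\]
and $\deg T'\le\deg T\cdot\delta^{4cr}$. The degree $[L_\lambda:\CC(\lambda)]$ is at most the number of irreducible components of a general fiber of $\lambda:T'\dashrightarrow\Af^r$. On the domain of $\lambda$, this fiber is cut out by $r$ equations of degree at most two. So it has at most $2^r\deg T'$ components.

There are at most $b^{4r}$ tuples $\lambda$. Hence $\beta(M_T)\le \deg T\cdot(2\delta^{8c})^r$.
\end{proof}

Taking $\delta=d$ and $T=\Af^\mu$ gives the upper bound in Theorem \ref{B}.

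\begin{proof}[Proof of Theorem \ref{C}]
There is an integer $r_n$ such that $|r_nK|$ is birational on every smooth projective $n$-fold of general type \cite{HM,Ta}. So a canonical model $X_0$ of volume at most $v$ is birational to a hypersurface $(G=0)$, with $G$ irreducible of degree $\delta\le r_n^nv$. Let $T\subset\Af^\mu$ be the closure of an irreducible component through $G$ of the set of polynomials of the same type. The generic point $F$ of $T$ is geometrically irreducible, because $G$ is irreducible of degree exactly $\delta$.

\textbf{Claim.} \emph{The variety $(F=0)$ is of general type, and $[X_0]\in M_T$.}

We may assume $\dim T>0$. Choose $\Spec O\to T$ sending the generic point to $F$ and the closed point to $G$. The two types agree, so the roots of $F_1$ are integral and have distinct reductions. By Lemma \ref{smooth}, $(F=0)$ has a smooth projective birational model $\cX'$ over $O$.

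The divisor $(G=0)$ on $(F=0)\subset\Af^{n+1}_O$ defines a valuation with residue field $\kappa(X_0)$, which is not ruled. Exceptional divisors over a regular scheme are ruled, by a theorem of Abhyankar. So this valuation is that of the special fiber of $\cX'$. That fiber is thus birational to $X_0$, and the claim follows from invariance of plurigenera.

Only finitely many varieties $T$ arise in this way. By B\'ezout's inequality, those with a given $\delta$ have total degree at most $\delta^{c}\delta^{c\mu}$. By the claim, the varieties $M_T$ cover the locus of canonical models of volume at most $v$. So every $M$ in the statement equals some $M_T$. It remains to sum the bound of Proposition \ref{count} over all $T$ and all $\delta\le r_n^nv$.
\end{proof}

\section{Normal Crossing Boundary Divisors}\label{lower}

We now prove the lower bound in Theorem \ref{B}. The \emph{incidence type} of an $n$-dimensional simple normal crossing variety consists of two pieces of data, taken up to isomorphism. The first is the graph that records which components meet. The second is the number of common points of each set of $n+1$ components.

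\begin{lemma}\label{divisor}
Let $X_0$ be the special fiber of a semistable degeneration of smooth hypersurfaces of degree $d$. Suppose that $K_{X_0}$ is ample and that $\operatorname{Sing}X_0$ is nonempty and connected. Then $\Mb_{n,d}$ has a boundary divisor whose general member has simple normal crossings and the same incidence type as $X_0$.
\end{lemma}
\begin{proof}
By \cite{Fr}, the sheaf $\mathcal T^1_{X_0}$ is the trivial line bundle on the reduced singular locus. So $h^0(\mathcal T^1_{X_0})=1$. Let $(R,\mathfrak m)$ be the universal deformation ring of $X_0$. Let $I\subset R$ be the ideal of the locus of locally trivial deformations \cite{FK}.

In characteristic zero, infinitesimal automorphisms of trivial affine deformations lift. So the obstruction to local triviality over $R/\mathfrak mI$ is a well defined element
\[
\theta\in H^0(\mathcal T^1_{X_0})\otimes I/\mathfrak mI=I/\mathfrak mI.
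\]
The family is locally trivial modulo $\mathfrak mI+(\theta)$. Hence $I=\mathfrak mI+(\theta)$, and $I$ is principal.

Since $X_0$ is Gorenstein, the germ of $\Mb$ at $[X_0]$ is the quotient of the deformation space by a finite group. The preimage of $\Mb_{n,d}$ meets $V(I)$, and none of its components lies in $V(I)$. So the intersection has codimension one. The incidence type does not change along $V(I)$.
\end{proof}

It remains to construct many incidence types. Put $N=n+1\ge3$.

\textbf{The subdivision.} Represent each point of $\mathbb R^{N+1}/\mathbb R(1,\dots,1)$ by the vector $u=(u_0,\dots,u_N)$ with $\min u_i=0$. The orthants $(u_i=0)$ are the maximal cones of the fan of $\PP^N$. Fix an even integer $k\geq2$, and let $\tau(s)$ be the distance from $\min(s,k)$ to $2\mathbb Z$.

Cut each orthant by the hyperplanes $u_j=1,\dots,k$. Each resulting region is the product of a unit cube with an orthant. Triangulate the cube by the hyperplanes $\tau(u_j)=\tau(u_l)$. Every cell is now the product of a unimodular simplex with an orthant. The cones over the cells define a smooth toric variety $\cY\to\Af^1$ with general fiber $\PP^N$. Its special fiber is a reduced simple normal crossing divisor.

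The bounded cells form a triangulated $N$-ball $\Pi$ with $(N+1)!\,k^N$ maximal simplices. It is the union of $N+1$ cubes $[0,k]^N$. It is also the barycentric subdivision of a complex of cubes of side two. In particular, $\Pi$ is determined by its graph.

\textbf{The polarization.} Let $h$ be the piecewise linear function on $[0,\infty)$ that vanishes on $[k,\infty)$ and has slope $s-k$ on $[s,s+1]$ for $s=0,\dots,k-1$. Put
\[
\varphi(u)=(2N+1)\sum_{j}h(u_j)+\sum_{j<l}|\tau(u_j)-\tau(u_l)|,\qquad \ell=(2N+1)k+N.
\]
The \emph{bend} of a function across a wall is the jump of its slope, measured with the primitive equation of the wall. It equals the degree of the associated line bundle on the invariant curve of that wall. There are three kinds of walls.
\begin{enumerate}
\item Across $u_j=s$ with $1\le s\le k$, the bend of $\varphi$ is at least $(2N+1)-2N=1$.
\item Across a wall $\tau(u_j)=\tau(u_l)$ inside a cube, the bend of $\varphi$ is $2$.
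\item Across a wall between two orthants, the bend of $\varphi$ is at least $-(N+1)\ell$, because all partial derivatives of $\varphi$ have absolute value at most $\ell$.
\end{enumerate}
The function $u_0$ has bend $1$ across the walls of the third kind, and bend $0$ across the others.

Up to integral affine equivalence, there are only finitely many pairs of adjacent cells, independently of $k$. So there is an integer $a=a(N)$ such that $\sum_D|D\cdot\gamma|\le a$ for every complete invariant curve $\gamma$. Here $D$ runs over the invariant prime divisors. Set $B=2a+1$, and let $k$ be the largest even integer with
\[
d\ge B\bigl((N+1)\ell+1\bigr).
\]
For large $d$, the integer $k$ is bounded below by a positive multiple of $d$.

Let $\eta$ be any set of interior lattice points of one fixed cube $[0,k]^N$. Let $D_\eta$ be the sum of the corresponding components of the special fiber. Let $\cL_\eta$ be the line bundle of the function $du_0+B\varphi$, twisted by $D_\eta$. It restricts to $\cO(d)$ on the general fiber. Both $\cL_\eta$ and $\cL_\eta+K_\cY$ have degree at least $B-2a=1$ on every complete invariant curve. So both are relatively very ample.

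\begin{proof}[Proof of the lower bound in Theorem \ref{B}]
A general member of $|\cL_\eta|$ is transversal to all strata of the special fiber. So near $t=0$ it is a semistable degeneration of hypersurfaces of degree $d$. Its special fiber $X_\eta$ has ample canonical class, by adjunction.

By Bertini's theorem, the components of $X_\eta$ correspond to the vertices of $\Pi$, and those of its singular locus correspond to the edges. Two of the latter meet whenever their edges lie in a common triangle. Hence $\operatorname{Sing}X_\eta$ is connected, and Lemma \ref{divisor} applies.

The incidence type of $X_\eta$ determines $\Pi$ together with the degrees of $\cL_\eta$ on the curves of its $(N-1)$-simplices, up to an automorphism of $\Pi$. Suppose $\eta$ and $\eta'$ give the same degrees. Then the difference of their characteristic functions is affine on $\Pi$. It vanishes on the other cubes, so $\eta=\eta'$.

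An automorphism of $\Pi$ is determined by the image of one ordered maximal simplex. So there are at most $((N+1)!)^2k^N$ automorphisms. Different incidence types give different boundary divisors, and therefore
\[
\beta(\Mb_{n,d})\ge\frac{2^{(k-1)^N}}{((N+1)!)^2\,k^N}\ge\exp(c\,d^{\,n+1})
\]
for all large $d$.
\end{proof}

\begin{thebibliography}{ABIP}
\bibitem[AV]{AV} D. Abramovich and A. Vistoli, \emph{Complete moduli for fibered surfaces}, arXiv:math/9804097.
\bibitem[Al94]{Al94} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).
\bibitem[Al02]{Al02} V. Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002).
\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of algebraic curves, II}, Springer, 2011.
\bibitem[ABIP]{ABIP} K. Ascher, D. Bejleri, G. Inchiostro and Zs. Patakfalvi, \emph{Wall crossing for moduli of stable log pairs}, Ann. of Math. 198 (2023).
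\bibitem[Ca]{Ca} F. Catanese, \emph{Chow varieties, Hilbert schemes and moduli spaces of surfaces of general type}, J. Algebraic Geom. 1 (1992).
\bibitem[Co]{Co} G. Collins, \emph{Quantifier elimination for real closed fields by cylindrical algebraic decomposition}, Lecture Notes in Comput. Sci. 33, Springer, 1975.
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[FK]{FK} H. Flenner and S. Kosarew, \emph{On locally trivial deformations}, Publ. RIMS 23 (1987).
\bibitem[Fr]{Fr} R. Friedman, \emph{Global smoothings of varieties with normal crossings}, Ann. of Math. 118 (1983).
\bibitem[Ga]{Ga} P. Gallardo, \emph{On the GIT quotient space of quintic surfaces}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem[HM]{HM} C. Hacon and J. McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).
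\bibitem[HMX]{HMX} C. Hacon, J. McKernan and C. Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. 20 (2018).
\bibitem[He]{He} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983).
\bibitem[Ho]{Ho} E. Horikawa, \emph{On deformations of quintic surfaces}, Invent. Math. 31 (1975).
\bibitem[IS]{IS} Y. Imayoshi and H. Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, in Holomorphic functions and moduli II, Springer, 1988.
\bibitem[Ko13]{Ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[Ko23]{Ko23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem[KSB]{KSB} J. Koll\'ar and N. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988).
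\bibitem[Mc]{Mc} C. McMullen, \emph{From dynamics on surfaces to rational points on curves}, Bull. Amer. Math. Soc. 37 (2000).
\bibitem[MZ]{MZ} F. Meng and Z. Zhuang, \emph{MMP for locally stable families and wall crossing for moduli of stable pairs}, arXiv:2311.01319.
\bibitem[Mo]{Mo} S. Mochizuki, \emph{Extending families of curves over log regular schemes}, J. Reine Angew. Math. 511 (1999).
\bibitem[Pa]{Pa} Zs. Patakfalvi, \emph{Arakelov--Parshin rigidity of towers of curve fibrations}, arXiv:1010.3069.
\bibitem[PX]{PX} Zs. Patakfalvi and C. Xu, \emph{Ampleness of the CM line bundle on the moduli space of canonically polarized varieties}, Algebr. Geom. 4 (2017).
\bibitem[Ra]{Ra} J. Rana, \emph{A boundary divisor in the moduli space of stable quintic surfaces}, arXiv:1407.7148.
\bibitem[Sa]{Sa} T. Saito, \emph{Log smooth extension of a family of curves and semi-stable reduction}, J. Algebraic Geom. 13 (2004).
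\bibitem[Sh]{Sh} H. Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. 122 (1997).
\bibitem[Si]{Si} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.
\bibitem[Ta]{Ta} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006).
\bibitem[Te]{Te} M. Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012).
\end{thebibliography}
\end{document}
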